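\documentclass[11pt]{amsart}

\usepackage[margin=.8in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{lmodern}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vo}{vol}
\DeclareMathOperator{\sgrad}{sgrad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\e{\epsilon}
\def\vp{\varphi}
\def\w{\omega}
\def\La{\Lambda}
\def\Th{\Theta}
\def\oB{\overline{B}}

\begin{document}
\title{Non-squeezing, Lipschitz constants, and Lagrangian grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guth asked how much of the volume of a large ball in $\R^{2n}$ must be left outside the unit cylinder by a symplectic embedding with Lipschitz constant $L$. For $n=2$, Sackel, Song, Varolgunes, and Zhu placed the answer between $L^{-2}$ and $L^{-1}$. We prove that it is of order $L^{-n}$ for every $n \geq 2$, and we find the sharp rate under an $L^{p}$ bound on the derivative for every $p \neq n$. For the lower bound we adapt Borman's localization of quasi-states at a superheavy level set, and show that a fine Lagrangian grid carries almost all of the displacement energy of a ball. For the upper bound we fold a ball so that only a thin neighborhood of finitely many parallel Lagrangian discs stays outside the cylinder.
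\end{abstract}

\maketitle


\section{Introduction and Results}

\subsection{An overview and statement of results}

In \cite{Gro85}, Gromov proved that for $R > 1$ the ball $B(R) = \{\abs{z} < R\} \subset \C^{n} = \R^{2n}$ has no symplectic embedding into the cylinder $Z = \{\abs{z_{1}} < 1\}$. So every symplectic embedding $\vp: B(R) \to \R^{2n}$ has a non-empty \emph{lost set}
\[
	E(\vp) = \vp^{-1}(\R^{2n} \setminus Z).
\]
When $n \geq 2$, an earlier lemma of Katok \cite{Kat73} shows that the volume of $E(\vp)$ can nevertheless be arbitrarily small. Katok's maps have very large derivatives, and Guth asked what happens when the Lipschitz constant is bounded, see \cite{SSVZ24}. The problem is to find the rate of decay, as $L \to \infty$, of
\[
	v(R, L) = \inf\left\{ \vo(E(\vp)) \mid \mbox{$\vp: B(R) \to \R^{2n}$ is an $L$-Lipschitz symplectic embedding} \right\}.
\]
For $n = 2$, Sackel--Song--Varolgunes--Zhu \cite{SSVZ24} proved that
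\begin{equation}\label{e: SSVZ}
	C^{-1}L^{-2} \leq v(R,L) \leq C\,L^{-1}
\end{equation}
and left open which exponent is correct. To our knowledge the gap in \eqref{e: SSVZ} has not been closed, and the exponent was not known in any dimension.

In this paper we determine the exponent in all dimensions. Our starting point is the argument with which Borman \cite{Bor13} reduces symplectic quasi-states: a Hamiltonian that Poisson commutes with a map $\Phi$ can be cut off to an arbitrarily thin neighborhood of a superheavy level set of $\Phi$, and the quasi-state does not change.

\subsubsection{The sharp rate in Guth's problem}

Our main theorem is the following.

\begin{theorem}\label{t: main}
	For every $n \geq 2$ and $R > 1$ there is a $C = C(n,R) > 0$ such that
	\[
		C^{-1}L^{-n} \leq v(R,L) \leq C\,L^{-n} \quad\mbox{for all $L \geq 1$.}
	\]
\end{theorem}

The lower bound for $n=2$ is the one in \eqref{e: SSVZ}. Its proof in \cite{SSVZ24} combines Gromov's waist inequality with a foliation by holomorphic curves, which is special to dimension four. Our proof uses neither.

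The same arguments apply to integral bounds on the derivative. Let $v_{p}(R,L)$ be the infimum of $\vo(E(\vp))$ over the symplectic embeddings with $\norm{D\vp}_{L^{p}(B(R))} \leq L$. Balls are convex, so $v_{\infty} = v$.

\begin{theorem}\label{t: sobolev}
	Let $n \geq 2$ and $R > 1$. If $n < p < \infty$, then there is a $C = C(n,R,p) > 0$ such that
	\[
		C^{-1}L^{-\frac{np}{p-n}} \leq v_{p}(R,L) \leq C\,L^{-\frac{np}{p-n}} \quad\mbox{for all $L \geq C$.}
	\]
	If $1 \leq p < n$, then $v_{p}(R,L) = 0$ for all sufficiently large $L$.
\end{theorem}

Thus Katok's flexibility survives a fixed $L^{p}$ bound on the derivative when $p < n$, and does not when $p > n$. The lower bounds in these two theorems are proved in Section~\ref{s: lower} and the upper bounds in Section~\ref{s: upper}. They come from the next two results.

\subsubsection{Lagrangian grids carry the displacement energy of a ball}

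Write $z_{k} = x_{k} + iy_{k}$. For $\ell > 0$ consider the \emph{Lagrangian grid}
\begin{equation}\label{e: grid}
	\La_{\ell} = \{z \in \C^{n} \mid \mbox{for each $k$, at least one of $x_{k}$ and $y_{k}$ lies in $\ell\Z$}\}.
\end{equation}
It is the product of $n$ square grids in the plane, and it consists of $2^{n}$ families of parallel Lagrangian planes. Let $e$ denote displacement energy, so that a ball of radius $R$ has $e = \pi R^{2}$.

\begin{theorem}\label{t: grid}
	For every closed Euclidean ball $\oB \subset \R^{2n}$ of radius $R$ and every $\ell > 0$,
	\[
		e(\La_{\ell} \cap \oB) \geq \pi R^{2} - C_{n}R\,\ell
		\quad\mbox{where}\quad C_{n} = 6\pi\sqrt{2n} + 2n.
	\]
\end{theorem}

In particular, for every $R > 1$ the ball $B(R)$ contains a compact $n$-dimensional set that no symplectomorphism of $\R^{2n}$ maps into $Z$. The closest earlier result is due to Swoboda--Ziltener \cite{SwoZil13}, who found such a set in the closed ball of radius $\sqrt{2}$. Their set also obstructs embeddings that are only defined near it. Theorem~\ref{t: grid} is proved in Section~\ref{s: grid}.

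\subsubsection{Squeezing the complement of parallel Lagrangian discs}

One of the $2^{n}$ families in \eqref{e: grid} is
\[
	\Pi_{\ell} = \{(x,y) \in \R^{n} \times \R^{n} \mid x \in \ell\Z^{n}\}.
\]
It meets a ball in finitely many disjoint flat Lagrangian discs.

\begin{theorem}\label{t: discs}
	For every $n \geq 2$ and $R > 1$ there are $\ell, C > 0$ with the following property.
	For each $\delta \in (0, \tfrac{1}{4}]$ there is a symplectic embedding
	$\vp_{\delta}: B(R) \to \R^{2n}$ such that
	\begin{equation}\label{e: discs}
		E(\vp_{\delta}) \subset \{z \mid \dist(z, \Pi_{\ell}) < \delta\}
		\quad\mbox{and}\quad
		\abs{D\vp_{\delta}(z)} \leq \frac{C}{\dist(z,\Pi_{\ell}) + \delta}\,.
	\end{equation}
	Furthermore $B(R) \setminus \Pi_{\ell}$ embeds symplectically into $Z$.
\end{theorem}

The other problem studied in \cite{SSVZ24} asks for the least dimension of a set whose removal allows a ball to be squeezed. Call a compact set $X \subset \oB(R)$ a \emph{barrier} if $B(R) \setminus X$ embeds symplectically into $Z$. Call it an \emph{ambient barrier} if for every $\delta > 0$ there is a symplectic embedding $\vp: B(R) \to \R^{2n}$ whose lost set lies within distance $\delta$ of $X$. The following is proved in Section~\ref{s: barriers}.

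\begin{corollary}\label{c: dimension}
	Let $n \geq 2$. For $R > 1$ the least Hausdorff dimension of an ambient barrier is $n$,
	and for $R > \sqrt{2}$ the least Hausdorff dimension of a barrier is $n$.
	Both statements also hold for Minkowski dimension.
\end{corollary}

Two borderline cases are not settled here. We do not determine the behavior of $v_{p}$ at $p = n$. We also do not prove that barriers, as opposed to ambient barriers, have dimension at least $n$ when $1 < R \leq \sqrt{2}$. For $n=2$ and Minkowski dimension this is known from \cite{SSVZ24}.

\subsection{Notations and Conventions}

We use $\w = \sum dx_{k} \wedge dy_{k}$ and define $\sgrad H$ by $\w(\sgrad H, \cdot) = -dH$. The flow $\phi_{H}^{t}$ therefore solves
\[
	\dot{x} = -\partial_{y}H \quad\mbox{and}\quad \dot{y} = \partial_{x}H,
\]
and we write $\phi_{H} = \phi_{H}^{1}$. All embeddings are smooth. Matrices carry the operator norm, so $\abs{D\vp} \geq 1$ whenever $\vp$ is symplectic. We write $\vo$ for Lebesgue measure on $\R^{2n}$, $\vo_{n}$ for Lebesgue measure on an $n$-plane, and $\cH^{n}$ for Hausdorff measure. Constants called $C$ may change from line to line, but they never depend on $\vp$, $L$, or $\delta$.

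The \emph{displacement energy} $e(X)$ of a compact set $X \subset \R^{2n}$ is the infimum of $\int_{0}^{1}(\max H_{t} - \min H_{t})\,dt$ over the compactly supported Hamiltonians whose time-one map takes $X$ off itself. It is invariant under symplectomorphisms of $\R^{2n}$, and compact subsets of $\{\abs{z_{1}} < r\}$ have $e \leq \pi r^{2}$. We will also use the \emph{extension after restriction principle} \cite[Appendix A]{Sch05}: a symplectic embedding $B(R) \to \R^{2n}$ agrees on any smaller concentric ball with a symplectomorphism of $\R^{2n}$.

\subsection{Spectral invariants, superheavy sets, and barriers}\label{s: background}

The only hard input to Theorems~\ref{t: main}--\ref{t: grid} is Viterbo's spectral invariant for compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ \cite[Section 4]{Vit92}. See \cite{FraSch07} for a Floer theoretic construction. Evaluated on the time-one maps of autonomous Hamiltonians, it gives a functional $c: C^{\infty}_{c}(\R^{2n}) \to \R$ with four properties.
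\begin{itemize}
	\item[(1)] \emph{Monotonicity}: $c(H) \leq c(K)$ whenever $H \leq K$.
	\item[(2)] \emph{Subadditivity}: $c(H+K) \leq c(H) + c(K)$ whenever $\{H,K\} = 0$.
	\item[(3)] \emph{Energy-capacity inequality}: $c(H) \leq e(\supp H)$.
	\item[(4)] \emph{Normalization}: $\sup\{c(H) \mid \supp H \subset B\} = \pi r^{2}$ for an open Euclidean ball $B$ of radius $r$.
\end{itemize}
Property (2) is the triangle inequality applied to $\phi_{H+K} = \phi_{H}\phi_{K}$.

On suitable closed manifolds, Entov and Polterovich homogenize spectral invariants to obtain symplectic quasi-states $\zeta$ \cite{EntPol06}. They show that a product of fine one-skeleta in $S^{2} \times \dots \times S^{2}$ is superheavy \cite{EntPol06, EntPol09}, and $\La_{\ell}$ is the Euclidean version of this set. In the proof of \cite[Lemma 2.2]{Bor13}, Borman takes a function $H$ that Poisson commutes with $\Phi$ and a bump function $\theta$ of $\Phi$, and splits $H$ into the commuting pieces
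\begin{equation}\label{e: split}
	H = \theta H + (1-\theta)H.
\end{equation}
If $\theta = 1$ on a superheavy level set, then $\zeta$ vanishes on the second piece. Hence $\zeta(H) = \zeta(\theta H)$ however steep $\theta$ is. We will run this argument with $c$ in place of $\zeta$, where the second piece costs $O(\ell)$. The additional observation is that \emph{every} function can be made to commute with the cutoffs around $\La_{\ell}$, by moving its argument a distance $O(\ell)$.

Lagrangian barriers were discovered by Biran \cite{Bir01}. In dimension four, \cite{SSVZ24} shows that a single Lagrangian disc is a barrier when $R \leq \sqrt{2}$, and Brendel's appendix to that paper gives two-dimensional barriers for $R < \sqrt{3}$. Opshtein--Schlenk \cite{OpsSch24} then showed that products of two planar grids give barriers in four-dimensional balls of any radius. So for $n=2$ the existence of two-dimensional barriers in Corollary~\ref{c: dimension} is theirs. In all dimensions, Haim-Kislev--Hind--Ostrover \cite{HHO24} found barriers made of symplectic submanifolds of codimension two. Guth's problem requires more than a barrier, since the embedding must be defined, and Lipschitz, on the whole ball.

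Our embeddings are a variant of the folding and wrapping constructions of Lalonde--McDuff \cite{LalMcD95} and Schlenk \cite{Sch05}. Folding is also behind the upper bound in \eqref{e: SSVZ}, where the loss occurs along hypersurfaces. To confine the loss to codimension $n$ we imitate \eqref{e: split}. Each lift in the folding is made in two steps, one by a Hamiltonian of size $O(\ell)$ and one by a Hamiltonian that vanishes away from the Lagrangian planes.


\section{Proving Theorem~\ref{t: grid} and the lower bounds}

Fix $\ell > 0$ and put $d = \sqrt{2n}\,\ell$. Following the pattern of \cite{Bor13}, we use a linear, order preserving map $\Th$ whose image commutes with a cutoff function. What we need is contained in three lemmas, which are proved in Section~\ref{s: lemmas1}.

\begin{lemma}\label{l: Th}
	For each $\eta \in (0, \ell/6)$ there are smooth maps $\kappa: \R^{2n} \to \R^{2n}$
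	and $\theta: \R^{2n} \to [0,1]$ with the following properties.
	\begin{enumerate}
		\item[(i)] $\abs{\kappa(z) - z} \leq d$ for all $z$.
		\item[(ii)] $\theta = 1$ near $\La_{\ell}$, and $\supp\theta$ lies within distance $3\sqrt{n}\,\eta$ of $\La_{\ell}$.
		\item[(iii)] For every $G \in C^{\infty}(\R^{2n})$, the function $\Th(G) := G \circ \kappa$
		satisfies $\{\Th(G), \theta\} = 0$.
	\end{enumerate}
\end{lemma}

The second lemma takes the place of superheaviness.

\begin{lemma}\label{l: cheap}
	If $X$ is a compact subset of an open Euclidean ball of radius $R$ and $X \cap \Pi_{\ell} = \emptyset$,
	then $e(X) \leq 2nR\,\ell$.
\end{lemma}

For $\sigma \in \{x,y\}^{n}$, let $\pr_{\sigma}: \R^{2n} \to \R^{n}$ be the projection whose $k$-th component is $x_{k}$ or $y_{k}$, as specified by $\sigma$.

\begin{lemma}\label{l: projection}
	If a compact set $X \subset \R^{2n}$ meets every translate of $\La_{\ell}$, then
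	$\vo_{n}(\pr_{\sigma}X) \geq (\ell/2)^{n}$ for some $\sigma$.
\end{lemma}

\subsection{Localizing the spectral invariant at the grid}\label{s: grid}

\begin{proof}[Proof of Theorem~\ref{t: grid}]
	If $R \leq 3d$ the claimed bound is negative, so assume $R > 3d$.
	Write $B_{r}$ for the open ball of radius $r$ concentric with $\oB$.
	Let $H$ be any Hamiltonian with compact support in $B_{R-3d}$. Pick a $G \geq 0$ that has
	compact support in $B_{R-d}$ and equals $\max\abs{H}$ on $B_{R-2d}$.
	By Lemma~\ref{l: Th}(i), for every $\eta$ we have
	\[
		H \leq \Th(G) \quad\mbox{and}\quad \supp \Th(G) \subset B_{R}.
	\]
	By Lemma~\ref{l: Th}(iii) the functions $\theta\,\Th(G)$ and $(1-\theta)\,\Th(G)$ Poisson commute.
	The support of the second one misses $\La_{\ell} \supset \Pi_{\ell}$.
	Properties (1)--(3) of $c$ and Lemma~\ref{l: cheap} therefore give
	\begin{align}\label{e: localize}
		c(H) \leq c(\Th(G)) &\leq c\big(\theta\,\Th(G)\big) + c\big((1-\theta)\,\Th(G)\big) \notag\\
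		&\leq e(\supp\theta \cap \oB) + 2nR\,\ell.
	\end{align}
	A diffeomorphism that displaces the compact set $\La_{\ell} \cap \oB$ also displaces a neighborhood of it.
	By Lemma~\ref{l: Th}(ii), that neighborhood contains $\supp\theta \cap \oB$ once $\eta$ is small.
	Since \eqref{e: localize} holds for every $\eta$, it follows that
	\[
		c(H) \leq e(\La_{\ell} \cap \oB) + 2nR\,\ell.
	\]
	By property (4), the supremum of the left side over $H$ is
	$\pi(R-3d)^{2} \geq \pi R^{2} - 6\pi\sqrt{2n}\,R\,\ell$.
\end{proof}

\subsection{The lower bounds in Theorems~\ref{t: main} and \ref{t: sobolev}}\label{s: lower}

Given $R > 1$, fix radii $1 < R_{1} < R_{2} < R$ and then fix $\ell$ so small that
\[
	\pi R_{2}^{2} - C_{n}R_{2}\,\ell > \pi R_{1}^{2}.
\]
For a symplectic embedding $\vp: B(R) \to \C^{n}$ with first component $\vp_{1}: B(R) \to \C$, consider the compact set
\[
	X_{\vp} = \{z \in \oB(R_{2}) \mid \abs{\vp_{1}(z)} \geq R_{1}\} \subset E(\vp).
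\]
Theorem~\ref{t: grid} allows any center, so $e\big((\La_{\ell} + a) \cap \oB(R_{2})\big) > \pi R_{1}^{2}$ for every $a \in \R^{2n}$. By extension after restriction, the image of this set under $\vp$ has the same displacement energy, and so it is not contained in $\{\abs{z_{1}} < R_{1}\}$. We conclude that
\begin{equation}\label{e: meets}
	\mbox{$X_{\vp}$ meets every translate of $\La_{\ell}$.}
\end{equation}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t: main}]
	By \eqref{e: meets} and Lemma~\ref{l: projection}, there is a $\sigma$ for which
	$Q = \pr_{\sigma}(X_{\vp})$ has $\vo_{n}(Q) \geq (\ell/2)^{n}$.
	Suppose that $\vp$ is $L$-Lipschitz with $L \geq 1$, and put $r = \min(R_{1}-1,\, R - R_{2})/L$.
	The open ball of radius $r$ around any point of $X_{\vp}$ lies in $E(\vp)$.
	So for each $q \in Q$ the slice $E(\vp) \cap \pr_{\sigma}^{-1}(q)$ contains an $n$-dimensional
	ball of radius $r$. Fubini's theorem gives $\vo(E(\vp)) \geq C^{-1}L^{-n}$.
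\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t: sobolev}]
	Let $n < p < \infty$ and keep $\sigma$ and $Q$ as above.
	Fix a smooth $\chi: \R^{2n} \to [0,1]$ with compact support in $B(R)$ and $\chi = 1$ on $\oB(R_{2})$, and set
	\[
		u = \max\big(\chi \cdot \min(\abs{\vp_{1}}, R_{1}) - 1,\; 0\big).
	\]
	This is a compactly supported Lipschitz function that vanishes outside $E(\vp)$ and equals $R_{1}-1$ on $X_{\vp}$.
	On each plane $\pr_{\sigma}^{-1}(q)$ its gradient is almost everywhere at most
	$\abs{D\vp} + R_{1}\abs{\nabla\chi} \leq C\abs{D\vp}$.

	For a bounded open $\Omega \subset \R^{n}$ and $u \in W^{1,p}_{0}(\Omega)$, the Sobolev inequality
	\cite[Theorem 7.10]{GilTru01} states that
	$\sup\abs{u} \leq C(n,p)\,\vo_{n}(\Omega)^{1/n - 1/p}\norm{\nabla u}_{L^{p}}$.
	Apply it in the plane $\pr_{\sigma}^{-1}(q)$ with $\Omega = \{u > 0\}$ and take $n$-th powers.
	For every $q \in Q$ this gives
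	\[
		1 \leq C\, \vo_{n}\big(E(\vp) \cap \pr_{\sigma}^{-1}(q)\big)^{1-n/p}
		\left(\int_{B(R) \cap \pr_{\sigma}^{-1}(q)} \abs{D\vp}^{p}\right)^{n/p}.
	\]
	Integrating over $Q$ and using H\"older's inequality, we obtain
	\[
		(\ell/2)^{n} \leq C\,\vo(E(\vp))^{1-n/p}\,\norm{D\vp}_{L^{p}(B(R))}^{n},
	\]
	which is the claimed bound.
\end{proof}

\subsection{Proofs of Lemmas~\ref{l: Th}, \ref{l: cheap}, and \ref{l: projection}}\label{s: lemmas1}

\begin{proof}[Proof of Lemma~\ref{l: Th}]
	Choose a smooth non-decreasing $\kappa_{0}: \R \to \R$ with $\kappa_{0}(t+\ell) = \kappa_{0}(t) + \ell$
	and $\kappa_{0} = \ell/2$ on $[\eta, \ell-\eta]$. Then $\abs{\kappa_{0}(t) - t} \leq \ell$.
	Let $\kappa$ apply $\kappa_{0}$ to each of the $2n$ real coordinates, so that (i) holds.

	Choose a smooth $b: \R \to [0,1]$ with $b(t) = 0$ when $\dist(t, \ell\Z) \leq 2\eta$ and
	$b(t) = 1$ when $\dist(t,\ell\Z) \geq 3\eta$. Define
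	\[
		\Phi_{k}(z) = b(x_{k})\,b(y_{k}) \quad\mbox{and}\quad \theta = \prod_{k=1}^{n}(1-\Phi_{k}).
	\]
	All of the $\Phi_{k}$ vanish near $\La_{\ell}$. If $\theta(z) \neq 0$, then for each $k$ one of
	$x_{k}, y_{k}$ is within $3\eta$ of $\ell\Z$. This proves (ii).

	The function $\Phi_{k}$ depends only on $z_{k}$. On its support we have
	$\kappa_{0}'(x_{k}) = \kappa_{0}'(y_{k}) = 0$, and hence
	$\partial_{x_{k}}\Th(G) = \partial_{y_{k}}\Th(G) = 0$. So $\{\Th(G), \Phi_{k}\} = 0$ everywhere,
	and (iii) follows because $\theta$ is a function of $\Phi = (\Phi_{1}, \dots, \Phi_{n})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l: cheap}]
	By compactness there is an $\eta \in (0,\ell/2)$ such that each point of $X$ has $\dist(x_{k}, \ell\Z) \geq \eta$ for some $k$.
	Choose a smooth $\ell$-periodic $s: \R \to [0,\ell]$ with $s(t) = t$ on $[\eta, \ell - \eta]$, and let
	\[
		S = 2R\sum_{k=1}^{n} s(x_{k}), \quad\mbox{so that}\quad 0 \leq S \leq 2nR\,\ell.
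	\]
	The map $\phi_{S}$ adds $2R\,s'(x_{k})$ to $y_{k}$. It moves every point of $X$ by at least $2R$, so it displaces $X$.
	To get compact support, multiply $S$ by a cutoff with values in $[0,1]$ that equals $1$ near the trajectories of $X$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l: projection}]
	We have $\La_{\ell} = \bigcup_{\sigma}\pr_{\sigma}^{-1}(\ell\Z^{n})$. So the hypothesis says that the
	cube $[0,\ell)^{2n}$ is covered by the $2^{n}$ sets
	\[
		\{a \in [0,\ell)^{2n} \mid \pr_{\sigma}(a) \in \pr_{\sigma}(X) + \ell\Z^{n}\}.
	\]
	The set indexed by $\sigma$ has volume at most $\ell^{n}\vo_{n}(\pr_{\sigma}X)$, and
	one of the sets has volume at least $2^{-n}\ell^{2n}$.
\end{proof}


\section{Proving Theorem~\ref{t: discs}, the upper bounds, and Corollary~\ref{c: dimension}}

The embedding $\vp_{\delta}$ will be a composition of two maps. The first one opens up the $\delta$-neighborhood of $\Pi_{\ell}$ to a neighborhood of fixed width. It is explicit, and it carries all of the dependence on $\delta$.

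\begin{lemma}\label{l: open}
	Let $R > 0$ and $\ell \in (0,1]$. There is a $C = C(n,R,\ell)$ and, for each $\delta \in (0,\tfrac14]$,
	a symplectic embedding $T_{\delta}: B(R) \to B(3R+1)$ such that
	\[
		\abs{DT_{\delta}(z)} \leq \frac{C}{\dist(z,\Pi_{\ell}) + \delta}
	\]
	for all $z$, and $\dist(T_{\delta}(z), \Pi_{\ell}) \geq \ell/20$ whenever $\dist(z,\Pi_{\ell}) \geq \delta$.
	There is also a symplectic embedding $T_{0}: B(R) \setminus \Pi_{\ell} \to B(3R+1)$ whose image
	has distance at least $\ell/20$ from $\Pi_{\ell}$.
\end{lemma}

The second map does the squeezing. It does not depend on $\delta$, so we need no estimate on its derivative.

\begin{lemma}\label{l: fold}
	Let $n \geq 2$ and $A \geq 1$. There is an $\ell \in (0,1]$ and a symplectic embedding $\Psi$ of a
	neighborhood of $\oB(A)$ into $\R^{2n}$ such that
	\[
		\Psi(z) \in Z \quad\mbox{for all $z \in \oB(A)$ with $\dist(z,\Pi_{\ell}) \geq \ell/20$.}
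	\]
\end{lemma}

These lemmas are proved in Sections~\ref{s: open} and \ref{s: fold}.

\subsection{Theorem~\ref{t: discs} and the upper bounds}\label{s: upper}

\begin{proof}[Proof of Theorem~\ref{t: discs}]
	Take $\ell$ and $\Psi$ from Lemma~\ref{l: fold} with $A = 3R+1$, and take $T_{\delta}$ from
	Lemma~\ref{l: open} for this $\ell$. Since $D\Psi$ is bounded on $\oB(A)$, the embeddings
	$\vp_{\delta} = \Psi \circ T_{\delta}$ satisfy \eqref{e: discs}.
	The map $\Psi \circ T_{0}$ embeds $B(R) \setminus \Pi_{\ell}$ into $Z$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{t: main} and \ref{t: sobolev}]
	The planes in $\Pi_{\ell}$ have codimension $n$, and only finitely many of them meet any bounded set.
	So \eqref{e: discs} gives $\vo(E(\vp_{\delta})) \leq C\delta^{n}$ and $\norm{D\vp_{\delta}}_{L^{\infty}} \leq C/\delta$.
	For finite $p$ it gives
	\[
		\norm{D\vp_{\delta}}_{L^{p}}^{p} \leq C\int_{0}^{\sqrt{n}} \frac{r^{n-1}\,dr}{(r+\delta)^{p}} \leq
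		\begin{cases}
			C\,\delta^{n-p} &\mbox{if $p > n$}\\
			C &\mbox{if $p < n$.}
		\end{cases}
	\]
	If $p < n$, letting $\delta \to 0$ shows that $v_{p}(R,L) = 0$ for large $L$.

	If $n < p \leq \infty$, we have shown that $\norm{D\vp_{\delta}}_{L^{p}} \leq C\delta^{-(1-n/p)}$.
	For large $L$, choose $\delta \in (0,\tfrac14]$ so that the right side equals $L$. Then
	\[
		v_{p}(R,L) \leq C\delta^{n} \leq C\,L^{-n/(1-n/p)}.
	\]
	In Theorem~\ref{t: main}, the remaining bounded range of $L \geq 1$ is covered by the inclusion map, after enlarging $C$.
\end{proof}

\subsection{Opening up the Lagrangian planes}\label{s: open}

\begin{proof}[Proof of Lemma~\ref{l: open}]
	Let $a = \tfrac{1}{10}$. Fix a smooth $\chi: [0,\tfrac12] \to [0,1]$ that equals $1$ on $[0,\tfrac14]$,
	vanishes near $\tfrac12$, and has $\abs{\chi'} \leq 5$. For $\delta \in [0,\tfrac14]$ and $x \in \R^{n}$
	with $\abs{x} \leq \tfrac12$, put
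	\[
		f(x) = x + a\,\chi(\abs{x})\,\frac{x}{\rho} \quad\mbox{where}\quad \rho = \sqrt{\abs{x}^{2} + \delta^{2}}.
	\]
	Extend $f$ so that it commutes with translations by $\Z^{n}$ and is the identity outside the balls of radius
	$\tfrac12$ around $\Z^{n}$. When $\delta = 0$ we remove $\Z^{n}$ from the domain.

	On each of these balls $f$ is a radial map. Its profile $r \mapsto r + a\chi(r)\,r/\sqrt{r^{2}+\delta^{2}}$ is at least $r$,
	has derivative at least $\tfrac12$, and equals $r$ near $\tfrac12$. Therefore $f$ is a diffeomorphism onto its image, and
	\[
		\abs{f(x) - x} \leq a \quad\mbox{and}\quad \abs{Df(x)^{-1}} \leq 2.
	\]
	For $\delta > 0$ the value of the profile at $r = \delta$ exceeds $a/\sqrt{2} > \tfrac{1}{20}$,
	and for $\delta = 0$ all of its values exceed $a$. In both cases,
	$\dist(f(x), \Z^{n}) \geq \tfrac{1}{20}$ at every point of the domain with $\dist(x,\Z^{n}) \geq \delta$.

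	Define $T_{\delta}$ to be the cotangent lift of $x \mapsto \ell f(x/\ell)$, that is
	\[
		T_{\delta}(x,y) = \Big(\ell f(x/\ell),\; \big(Df(x/\ell)^{-1}\big)^{T}y\Big).
	\]
	This is a symplectic embedding, and it sends $B(R)$ into $\{\abs{x} < R+1,\, \abs{y} < 2R\} \subset B(3R+1)$.
	Since $\ell \leq 1$, the claims about the distance to $\Pi_{\ell}$ follow from the previous paragraph.

	For the derivative estimate it suffices to show, for $\delta > 0$, that both $Df$ and the derivative of
	$x \mapsto Df(x)^{-1}$ are bounded by $C/(\dist(x,\Z^{n}) + \delta)$.
	Where $\dist(x,\Z^{n}) \geq \tfrac14$ this holds because $Df$, $D^{2}f$, and $Df^{-1}$ are bounded uniformly in $\delta$.
	Where $\abs{x} \leq \tfrac14$ we have
	\[
		Df = \Big(1 + \frac{a}{\rho}\Big)I - \frac{a}{\rho}\cdot\frac{xx^{T}}{\rho^{2}}
		\quad\mbox{and}\quad
		Df^{-1} = \frac{\rho}{\rho+a}\,I + \frac{a}{\rho+a}\cdot\frac{\rho^{3}}{\rho^{3}+a\delta^{2}}\cdot\frac{xx^{T}}{\rho^{2}}\,.
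	\]
	To check the second formula, note that $Df$ has eigenvalue $1 + a\delta^{2}/\rho^{3}$ on $x$ and
	eigenvalue $1 + a/\rho$ on $x^{\perp}$. In particular $\abs{Df} \leq C/\rho$.
	Each of the four fractions in the formula for $Df^{-1}$ has norm at most $1$. Since $\abs{\nabla\rho} \leq 1$,
	each of them has derivative at most $C/\rho$. Finally $\rho \geq (\abs{x}+\delta)/\sqrt{2}$.
\end{proof}

\subsection{Folding with a loss in codimension $n$}\label{s: fold}

Let $m = n-1 \geq 1$ and write points of $\R^{2n}$ as $(x_{1}, y_{1}, w)$, where $w = (x',y') \in \R^{m} \times \R^{m}$. Let $P \subset \R^{2m}$ be the closed ball of radius $A$ around the origin. We will wrap the $x_{1}$-axis many times around a short circle, and keep the sheets apart by moving the fiber $P$ between one sheet and the next. The fiber moves are provided by the following lemma.

\begin{lemma}\label{l: fiber}
	For each integer $N \geq 1$ there is a $C_{0} = C_{0}(m,A,N)$ such that for every $\ell > 0$ there are
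	smooth functions $S_{j}, K_{j}: \R^{2m} \to [0,\infty)$, for $j = 1, \dots, N$, that have complete flows and
	satisfy the following.
	\begin{enumerate}
		\item[(i)] $S_{j} \leq C_{0}\,\ell$ everywhere.
		\item[(ii)] $K_{j}(w) = 0$ if $w \in P$ and $\dist(x', \ell\Z^{m}) \geq \ell/40$.
		\item[(iii)] If $\psi_{0} = \id$ and $\psi_{j} = \psi_{j-1}\,\phi_{S_{j}}\,\phi_{K_{j}}$, then
		$\psi_{0}(P), \dots, \psi_{N}(P)$ are pairwise disjoint.
	\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l: fold}]
	We first fix the constants. Let $\e = 1/(4A+3)$, choose an integer $N \geq 4A/\e$, and let $\tau = \e/(2N)$.
	With $C_{0}$ from Lemma~\ref{l: fiber}, choose $\ell \in (0,1]$ so that
	\begin{equation}\label{e: ell}
		\ell < \tau/4 \quad\mbox{and}\quad 8\,C_{0}\,\ell \leq \tau,
	\end{equation}
	and take $S_{j}, K_{j}, \psi_{j}$ for this $\ell$. Put $t_{j} = -A + j(\e - \tau)$, so $t_{0} = -A$ and $t_{N} \geq A$.
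	For $j = 1, \dots, N$ consider the intervals
	\[
		J_{j} = [t_{j} - \tfrac{\tau}{4},\, t_{j} + \tfrac{\tau}{4}] \,\subset\,
		I_{j} = (t_{j} - \tfrac{\tau}{2},\, t_{j} + \tfrac{\tau}{2}).
	\]
	Since $t_{j} \equiv -A - j\tau$ modulo $\e$ and $N\tau < \e$, the intervals $I_{j}$ are disjoint and
	\begin{equation}\label{e: inject}
		I_{1} \cup \dots \cup I_{N} \quad\mbox{projects injectively to $\R/\e\Z$.}
	\end{equation}

	Next we join the maps $\psi_{j}$ by a path. Choose smooth non-decreasing functions $\alpha_{j}, \beta_{j}: \R \to [0,1]$,
	each rising from $0$ to $1$, such that $\alpha_{j}' \leq 8/\tau$ and
	\[
		\supp\alpha_{j}' \subset (t_{j} - \tfrac{\tau}{4},\, t_{j})\,, \qquad
		\supp\beta_{j}' \subset (t_{j},\, t_{j} + \tfrac{\tau}{4}) \cap \{t \mid \dist(t,\ell\Z) < \ell/40\}.
	\]
	The last set is non-empty by \eqref{e: ell}. Define a smooth path $\{\gamma_{t}\}_{t \in \R}$ of
	symplectomorphisms of $\R^{2m}$ by
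	\[
		\gamma_{t} = \psi_{j-1}\,\phi_{S_{j}}^{\alpha_{j}(t)}\,\phi_{K_{j}}^{\beta_{j}(t)} \quad\mbox{for $t \in J_{j}$},
	\]
	and let it be locally constant elsewhere. So for $t$ outside the $J_{j}$ we have $\gamma_{t} = \psi_{i}$, where $i$ is the number of
	these intervals to the left of $t$. Choose a smooth $g: \R \to [0, 2A+1]$ that is supported in $\bigcup I_{j}$
	and equals $2A+1$ on $\bigcup J_{j}$, and set
	\[
		h_{t}(w) = g(t) + \sum_{j=1}^{N}\big(\alpha_{j}'(t)\,S_{j}(w) + \beta_{j}'(t)\,K_{j}(w)\big) \geq 0.
	\]
	Because $\alpha_{j}$ reaches $1$ before $\beta_{j}$ leaves $0$, we have
	$\partial_{t}\gamma_{t} = D\gamma_{t}(\sgrad h_{t})$.
	Hence the map $(t,w) \mapsto \gamma_{t}(w)$ pulls the symplectic form $\w'$ of $\R^{2m}$ back to $\w' - dt \wedge dh$.
	It follows that
	\[
		\Sigma(x_{1}, y_{1}, w) = \big(x_{1},\; y_{1} + h_{x_{1}}(w),\; \gamma_{x_{1}}(w)\big)
	\]
	is a symplectomorphism of $\R^{2n}$. We call its second component the \emph{height}. The map
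	\[
		W: \{y_{1} > -A-1\} \to \C \quad\mbox{where}\quad
		W(x_{1},y_{1}) = \sqrt{\e\,(y_{1}+A+1)/\pi}\;\exp(-2\pi i\,x_{1}/\e)
	\]
	preserves $dx_{1} \wedge dy_{1}$, and it identifies two points exactly when they differ by an element of $\e\Z \times 0$.
	Since $h \geq 0$, the composition
	\[
		\Psi = (W \times \id) \circ \Sigma
	\]
	is a symplectic immersion of $\{y_{1} > -A-1\} \subset \R^{2n}$.

	We claim that $\Psi$ is injective on $\oB(A)$, which implies that it embeds a neighborhood of $\oB(A)$.
	Suppose that two distinct points of $\oB(A)$ have the same image, and call their $x_{1}$-coordinates $t \leq t'$.
	The two points have equal heights, the sets $\gamma_{t}(P)$ and $\gamma_{t'}(P)$ intersect, and $t' - t \in \e\Z$.
	As $\Sigma$ is injective, $t' - t \geq \e$. There are two cases.

	If one of $t, t'$ lies in some $J_{j}$, then the height of that point is at least $-A + (2A+1) > A$.
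	By \eqref{e: inject} the other one lies outside $\bigcup I_{i}$, where $h = 0$, so the other point has height at most $A$.
	This is a contradiction.

	If neither lies in $\bigcup J_{j}$, we use that consecutive $t_{j}$ are less than $\e$ apart and that $t_{0} \leq t < t' \leq t_{N}$.
	Some $t_{j}$ with $j \geq 1$ lies strictly between $t$ and $t'$, and hence so does all of $J_{j}$.
	Then $\gamma_{t} = \psi_{i}$ and $\gamma_{t'} = \psi_{i'}$ with $i < i'$, which contradicts Lemma~\ref{l: fiber}(iii).

	Finally let $z \in \oB(A)$ have $\dist(z,\Pi_{\ell}) \geq \ell/20$. Then $\dist(x_{1},\ell\Z) \geq \ell/40$ or
	$\dist(x',\ell\Z^{m}) \geq \ell/40$, and either one forces $\beta_{j}'(x_{1})\,K_{j}(w) = 0$ for all $j$.
	At most one of the terms $\alpha_{j}'(x_{1})\,S_{j}(w)$ is non-zero, and it is at most $1$ by \eqref{e: ell}.
	So the height of $z$ is at most $A + (2A+1) + 1$, and the first component of $\Psi(z)$ satisfies
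	\[
		\abs{\Psi_{1}(z)}^{2} \leq \e\,(4A+3)/\pi < 1. \qedhere
	\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l: fiber}]
	On $\R^{m}$ let $s(\xi) = \tfrac{1}{\pi}\sum_{k}(1 - \cos\pi \xi_{k})$. Since $\abs{\sin \pi t} \geq 2\dist(t,\Z)$,
	\begin{equation}\label{e: s}
		0 \leq s \leq m \quad\mbox{and}\quad 2\dist(\xi,\Z^{m}) \leq \abs{\nabla s(\xi)} \leq \sqrt{m}.
	\end{equation}
	We construct $S_{j}$ and $K_{j}$ by induction. Along with them we construct numbers $0 = D_{0} \leq D_{1} \leq \cdots$,
	\emph{independent of $\ell$}, such that $\psi_{j}$ moves every point of $\R^{2m}$ by at most $D_{j}$.
	The same is then true of $\psi_{j}^{-1}$.

	At step $j$ put $r = A + 2D_{j-1}$, so that
	\begin{equation}\label{e: earlier}
		\psi_{j-1}^{-1}\psi_{i}(P) \subset \{\abs{w} \leq r\} \quad\mbox{for all $i < j$.}
	\end{equation}
	Fix a unit vector $\nu \in \R^{m}$ and a smooth $\chi: \R^{m} \to [0,1]$ that equals $1$ on $\{\abs{y'} \leq r+1\}$
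	and has support in $\{\abs{y'} < r+2\}$. With $\lambda_{j} = 20(A+r+2)$, define the non-negative functions
	\[
		S_{j}(w) = \lambda_{j}\,\ell\, s(x'/\ell), \qquad
		G(w) = (A+r+1)\,\chi(y')\,\big(\langle y', \nu\rangle + r + 2\big), \qquad
		K_{j} = G \circ \phi_{S_{j}}.
	\]
	The function $S_{j}$ depends only on $x'$ and $G$ depends only on $y'$, so their flows are complete shears.
	The flow of $K_{j}$ is $\phi_{S_{j}}^{-1}\phi_{G}^{t}\,\phi_{S_{j}}$, and therefore
	\begin{equation}\label{e: move}
		\phi_{S_{j}}\phi_{K_{j}}(x',y') = \phi_{G}\,\phi_{S_{j}}(x',y') = \big(x' - \nabla G(Y),\, Y\big)
		\quad\mbox{where}\quad Y = y' + \lambda_{j}\nabla s(x'/\ell).
	\end{equation}
	By \eqref{e: s} we may take $D_{j} = D_{j-1} + \lambda_{j}\sqrt{m} + \max\abs{\nabla G}$, which does not involve $\ell$.
	Property (i) then holds with $C_{0} = m\max_{j}\lambda_{j}$.

	If $w \in P$ and $\dist(x',\ell\Z^{m}) \geq \ell/40$, then \eqref{e: s} gives
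	$\abs{Y} \geq \lambda_{j}/20 - A = r+2$. So $\chi(Y) = 0$, which proves (ii).

	For (iii), by \eqref{e: earlier} it is enough to see that \eqref{e: move} sends every $w \in P$ out of
	$\{\abs{w} \leq r\}$. This is immediate if $\abs{Y} > r$. If $\abs{Y} \leq r$, then
	$\nabla G(Y) = (A+r+1)\,\nu$ and hence $\abs{x' - \nabla G(Y)} \geq r+1$.
\end{proof}

\subsection{The dimension of barriers}\label{s: barriers}

The last part of the proof below uses the non-squeezable set of Swoboda--Ziltener \cite{SwoZil13} and a general position argument as in Guggisberg--Ziltener \cite{GugZil24}. It relies on the following case of Chekanov's theorem \cite{Che98}. If $M \subset \R^{2n}$ is a closed Lagrangian submanifold on which all periods of $\lambda = \tfrac12\sum(x_{k}\,dy_{k} - y_{k}\,dx_{k})$ lie in $T\Z$ for some $T > 0$, then $e(M) \geq T$.

\begin{proof}[Proof of Corollary~\ref{c: dimension}]
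	Take $\ell$ from Theorem~\ref{t: discs}. The set $\Pi_{\ell} \cap \oB(R)$ is a barrier, and
	its Hausdorff and Minkowski dimensions equal $n$. By compactness, any neighborhood of it contains
	$\{z \in \oB(R) \mid \dist(z,\Pi_{\ell}) \leq \delta\}$ for small $\delta$, so it is an ambient barrier as well.
	Minkowski dimension is at least Hausdorff dimension, so it remains to show that $\cH^{n}(X) > 0$
	for the sets $X$ in the statement.

	Let $X$ be an ambient barrier, and now take $R_{2}$ and $\ell$ as in Section~\ref{s: lower}.
	By \eqref{e: meets}, each compact set $(\La_{\ell} + a) \cap \oB(R_{2})$ meets every lost set.
	It therefore comes arbitrarily close to $X$, and so it meets $X$.
	By Lemma~\ref{l: projection} some projection $\pr_{\sigma}(X)$ has positive measure, and hence $\cH^{n}(X) > 0$.

	Now let $R > \sqrt{2}$, and suppose that $\cH^{n}(X) = 0$ and that $\vp: B(R) \setminus X \to Z$ is a symplectic embedding.
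	For $\sqrt{2} < r < R$ consider the closed Lagrangian submanifold
	\[
		M = \{\exp(i\vartheta)\,\xi \mid \vartheta \in \R,\ \xi \in \R^{n},\ \abs{\xi} = r\}.
	\]
	On $M$ the angle $\vartheta$ is defined modulo $\pi$ and $\lambda = \tfrac12 r^{2}d\vartheta$, so the
	periods of $\lambda$ lie in $\tfrac12\pi r^{2}\,\Z$. Choose finitely many smooth loops that generate $H_{1}(M;\Z)$,
	and extend them to smooth maps of discs into $\oB(r)$. Let $M'$ be the union of $M$ and these discs.

	Since $n \geq 2$, the set $M'$ is a finite union of Lipschitz images of $[0,1]^{n}$.
	Also $\cH^{n}(X) = 0$ implies $\cH^{2n}(X \times [0,1]^{n}) = 0$. So the difference set $X - M'$ has measure zero,
	and there is a small vector $a$ with $M' + a \subset B(R) \setminus X$.
	By Stokes' theorem on the discs, the periods of $\lambda$ on $\vp(M+a)$ also lie in $\tfrac12\pi r^{2}\,\Z$.
	Chekanov's theorem gives $e(\vp(M+a)) \geq \tfrac12\pi r^{2} > \pi$, which is impossible for a compact subset of $Z$.
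\end{proof}


\end{document}
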